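\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{df}{Definition}
\newtheorem{cor}{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}

\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Gal}{\operatorname{Gal}}

\title{\bf Functoriality modulo $p$ for the special isogenies}
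\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Langlands functoriality modulo $p$ for all of Chevalley's special isogenies, for groups over a totally real field which are compact at infinity. Thus the groups of types $B_n$ and $C_n$ have the same Hecke eigensystems mod $2$, and Frobenius has a canonical square root on the eigensystems of $F_4$ mod $2$ and on those of $G_2$ mod $3$. These transfers have no counterpart in characteristic zero. For the proof, we pass to a simply laced group by Smith theory, and descend from it by the twisted trace formula. The two steps are linked by a positivity property of twisted characters at the places above $p$. No Galois representations are used.\footnote{{\it Mathematics Subject Classification}: 11F33, 11F70, 11F72, 22E55}
\end{abstract}

\section{Introduction}

Let $F$ be a totally real number field and $p$ a prime. We identify $\C$ with $\bar{\Q}_p$ once and for all.

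\medskip

\noindent Let $H$ be a semisimple group over $F$ which is \emph{definite}, meaning that $H(F\otimes\R)$ is compact. Its automorphic forms are functions on finite sets, and their Hecke eigenvalues can be reduced mod $p$, as in [Gro]. The resulting eigensystems are expected to correspond to Galois representations with values in $\hat{H}(\bar{\F}_p)$, when $H$ is an inner form of a split group. One therefore expects functoriality for homomorphisms of dual groups over $\bar{\F}_p$, whether or not they lift to characteristic zero. The simplest ones which do not lift are the inseparable isogenies. For adjoint simple groups, these are built from isomorphisms and maps of two kinds:
\begin{itemize}
\item The Frobenius $\Fr:\hat{H}\rightarrow\hat{H}$.
\item The \emph{special isogenies} $\tau:\hat{H}\rightarrow\hat{H}'$, which exchange long and short roots.
\end{itemize}
Functoriality for Frobenius is trivial: one raises the values of an eigenfunction to the $p$th power. The special isogenies exist for the types $B_n$, $C_n$ and $F_4$ when $p=2$, and for $G_2$ when $p=3$. They are the maps responsible for the groups of Suzuki and Ree. They are bijective on $\bar{\F}_p$-points, so $H$ and $H'$ ought to have the same eigensystems mod $p$. However, there is no corresponding map between the automorphic spectra in characteristic zero which one could try to reduce.

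\medskip

\noindent The closest earlier work is that of Treumann and Venkatesh [TV], which has precursors in [Ash] and [Clo]. Suppose $H$ is the group of fixed points of an automorphism $\sigma$ of order $p$ of a larger group $G$. They show by Smith theory that mod $p$ eigensystems pass from $H$ to $G$, and they observe that the maps of dual groups which arise can involve special isogenies. Feng [Fen] has developed a local theory along the same lines. The target of these transfers is always the larger group $G$. As far as we know, the transfer from $H$ to $H'$ has not been established for any special isogeny.

\medskip

\noindent In this paper we establish it in all cases. This is Theorem C below. The starting point is that a simply laced group $G$ with a diagram automorphism $\sigma$ can be folded in two ways. One may take the fixed points $H=G^{\sigma}$, or one may take a group $H'$ with dual group $\hat{G}^{\sigma}$. The types are as follows, with $n\geq 2$:
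$$
\begin{array}{c|cccc}
G & A_{2n-1} & D_{n+1} & E_6 & D_4\\ \hline
p & 2&2&2&3\\
H & C_n & B_n & F_4 & G_2\\
H' & B_n & C_n & F_4 & G_2
\end{array}
$$
We go up from $H$ to $G$ mod $p$ in Theorem A, and down from $G$ to $H'$ in characteristic zero in Theorem B. The composite turns out to be governed by the special isogeny. Let us state the three theorems.

\medskip

\noindent From now on, $H$ and $H'$ are simply connected definite groups over $F$, whose types and $p$ form a column of the table. We assume that $H'$ is split at all finite places not dividing $p$. This is automatic for $F_4$ and $G_2$. In type $B_n$ one may take the spin group of a sum of squares, and in type $C_n$ the unitary group of the standard hermitian form over the quaternion algebra $(-1,-1)_F$. In Section 2 we construct a definite group $G$ with $G^{\sigma}=H$.

Let $S$ be a sufficiently large finite set of finite places, containing those above $p$. Outside $S$ we have spherical Hecke algebras $\cH(\cdot)$, with coefficients in $\Z_{(p)}$. We put
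$$
\T={\bigotimes}_{v\notin S}\cH(G_v)^{\sigma}.
$$
Restriction of functions gives a homomorphism $\Br$ from $\T$ to the mod $p$ Hecke algebra of $H$. The inclusion $\hat{H}'\subset\hat{G}$ gives a homomorphism $b$ from $\T$ to the Hecke algebra of $H'$. Let $\cA$ be the space of locally constant complex functions on $G(F)\backslash G(\A_F^f)$ which are spherical outside $S$. It carries commuting actions of $\T$ and $G_S\rtimes\langle\sigma\rangle$. For a character $\eta$ of $\T$, and $f_S\in C_c^{\infty}(G_S\sigma)$, we write $\Theta_{\eta}(f_S)$ for the trace of $f_S$ on the $\eta$-eigenspace. The following terminology is adapted from Labesse [La1].

\begin{df}
Let $w$ be a finite place. A function on $G_w\sigma$ is stabilizing if its orbital integrals at strongly regular elements vanish off the elliptic set, and are constant on stable conjugacy classes.
\end{df}

\noindent Here a semisimple element is strongly regular if its centralizer in $G$ is a torus, and it is then elliptic if this torus is anisotropic. We write $\eta_{\pi}$ for the character of the Hecke algebra attached to an automorphic representation $\pi$.

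\begin{thmA}
Let $\pi$ be an automorphic representation of $H$, unramified outside $S$. Then there are a character $\eta:\T\rightarrow\bar{\Z}_p$ and a function $f_S=\otimes_{v\in S}f_v$ such that:
\begin{itemize}
\item $\eta\equiv\eta_{\pi}\circ\Br$ modulo the maximal ideal of $\bar{\Z}_p$,
\item $f_w$ is stabilizing for every $w|p$,
\item $\Theta_{\eta}(f_S)\neq 0$.
\end{itemize}
\end{thmA}

\noindent Smith theory alone gives an automorphic $\eta$ with the first property. To descend, one needs a nonzero \emph{twisted} trace, and one must know that it is not accounted for by some other endoscopic group. This is the role of the last two properties. We obtain them by summing $\Theta_{\eta}$ over all $\eta$ in the given congruence class. Near $\sigma$, at the places above $p$, the sum turns out to be exactly a positive multiple of the orbital integral of $\sigma$. So the test function at $p$ may be chosen almost at will. The argument is in the spirit of Brauer's second main theorem and the theory of $p$-permutation modules [Bro]. In the untwisted setting, freedom to change the behavior at $p$ within a congruence class is exploited in [FS].

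\begin{thmB}
Suppose $\Theta_{\eta}(f_S)\neq0$, where $f_S=\otimes f_v$ and $f_w$ is stabilizing for every $w|p$. Then there is an automorphic representation $\pi'$ of $H'$, unramified outside $S$, such that $\eta=\eta_{\pi'}\circ b$.
\end{thmB}

\noindent The proof follows the method used for base change in [La1]. It relies on endoscopic transfer, the fundamental lemma, and the stabilization of the twisted trace formula, which we quote in Section 5. Both $G$ and $H'$ are anisotropic, so their trace formulas have only elliptic terms.

\begin{df}
A mod $p$ eigensystem for $H$ is a family $c=(c_v)$ of semisimple conjugacy classes in $\hat{H}(\bar{\F}_p)$, given for almost all $v$. We identify two families if they agree almost everywhere. We say $c$ is automorphic if it is the reduction of the Satake parameters of an automorphic representation of $H$.
\end{df}

\begin{thmC}
Let $\tau:\hat{H}\rightarrow\hat{H}'$ be the special isogeny. If $c$ is an automorphic mod $p$ eigensystem for $H$, then $\tau(c)$ is an automorphic mod $p$ eigensystem for $H'$. If $H$ is also split at all finite places not dividing $p$, then $c\mapsto\tau(c)$ is a bijection between the two sets of automorphic eigensystems.
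\end{thmC}

\noindent There is no hypothesis on $c$. It may be Eisenstein or endoscopic, and it may come from any weight and level. On the other hand, we make no claim at the places in $S$, nor about torsion classes for groups which are not definite. For the exceptional groups one has $H=H'$, and the theorem takes a concrete form.

\begin{cor}
Let $H$ be the definite group of type $G_2$ with $p=3$, or of type $F_4$ with $p=2$. Then $\tau$ permutes the automorphic mod $p$ eigensystems, and $\tau^2=\Fr$. Let $r$ be the representation of $\hat{H}$ of dimension $7$ or $26$, respectively. For every automorphic representation $\pi$ of $H$ there is another one, $\widetilde{\pi}$, such that
$$
L_v(s,\pi,\mathrm{Ad})^{-1}\equiv L_v(s,\pi,r)^{-1}L_v(s,\widetilde{\pi},r)^{-1}
$$
for almost all $v$, as polynomials in $q_v^{-s}$ over $\bar{\F}_p$.
\end{cor}

\section{Folding and the special isogenies}

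\subsection{Two ways to fold a root system}

Let $G_0$ be the split simply connected group whose type is given by the table. Fix a pinning, with maximal torus $T$ and Weyl group $W$, and let $\sigma$ be a pinned automorphism of order $p$. The lattice $X=X_*(T)$ has the simple coroots as a basis. This basis is permuted by $\sigma$, and two distinct members of an orbit are orthogonal. We recall some standard facts, see [St1] and Chapter 1 of [KS].

The group $H_0=G_0^{\sigma}$ is split, connected and simply connected, with maximal torus $T^{\sigma}$ and Weyl group $W^{\sigma}$. Its cocharacter lattice is $X^{\sigma}$. An orbit $I$ of simple roots of $G_0$ gives the simple root and coroot
$$
\alpha_I=\alpha|_{X^{\sigma}}\quad(\alpha\in I),\qquad \alpha_I^{\vee}={\sum}_{\alpha\in I}\alpha^{\vee}.
$$
The dual group $\hat{G}$ is adjoint, and $\hat{G}^{\sigma}$ is connected and adjoint. Let $H_0'$ be the split group with this dual. Its cocharacter lattice is the group of coinvariants $X_{\sigma}$, its Weyl group is $W^{\sigma}$, and its simple roots and coroots are
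$$
\beta_I={\sum}_{\alpha\in I}\alpha,\qquad \beta_I^{\vee}=\text{the image of $\alpha^{\vee}$}\quad(\alpha\in I).
$$
The groups $H$ and $H'$ are inner forms of $H_0$ and $H_0'$. Consider the natural map and the norm,
$$
i:X^{\sigma}\rightarrow X_{\sigma},\qquad N=1+\sigma+\cdots+\sigma^{p-1}:X_{\sigma}\rightarrow X^{\sigma}.
$$
They are $W^{\sigma}$-equivariant, and both composites are multiplication by $p$. Moreover,
$$
i(\alpha_I^{\vee})=|I|\beta_I^{\vee},\quad \beta_I\circ i=|I|\alpha_I,\qquad
N(\beta_I^{\vee})=\tfrac{p}{|I|}\alpha_I^{\vee},\quad \alpha_I\circ N=\tfrac{p}{|I|}\beta_I.
$$
By the isogeny theorem [St2], $N$ and $i$ are the maps on characters induced by isogenies over $\bar{\F}_p$,
$$
\tau:\hat{H}\rightarrow\hat{H}',\qquad \tau':\hat{H}'\rightarrow\hat{H}.
$$
These are the special isogenies. On the maximal tori, both $\tau\tau'$ and $\tau'\tau$ are the $p$th power map $\Fr$.

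\subsection{A definite form of $G_0$}

\begin{lem}
There is a definite form $G$ of $G_0$ over $F$, on which $\sigma$ is defined over $F$, such that $G^{\sigma}=H$.
\end{lem}

\begin{proof}
The roots of $G_0$ restrict to roots of $H_0$. So the center of $H_0$ is central in $G_0$, and $H_0^{\mathrm{ad}}\times\langle\sigma\rangle$ acts on $G_0$. Let $a$ be a Galois cocycle in $H_0^{\mathrm{ad}}$ defining $H$. The opposition involution of the diagram of $G_0$ is either trivial or equal to $\sigma$. Let $\varepsilon:\Gal(\bar{F}/F)\rightarrow\langle\sigma\rangle$ be trivial in the first case, and the character of $F(\sqrt{-1})$ in the second. We let $G$ be the twist of $G_0$ by $a\varepsilon$. Then $\sigma$ is rational, and $G^{\sigma}=H$.

The compact real form of $G_0$ is its twist by the Chevalley involution $\omega$ of the pinning. This commutes with $\sigma$, and restricts to the Chevalley involution of $H_0$, which is given by some $h\in H_0^{\mathrm{ad}}$. The automorphism $h^{-1}\omega$ is trivial on $H_0$. Hence it fixes the principal $\mathfrak{sl}_2$-triple of the pinning, and is pinned. So it is the opposition involution. At a real place $a$ is cohomologous to $h$, because $H$ is definite. Therefore $a\varepsilon$ is cohomologous to $\omega$.
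\end{proof}

\noindent We take $S$ so large that, for $v\notin S$, all our groups have reductive models over $\cO_v$, with $\sigma$ acting on that of $G$, and the cocycle $a$ is trivial over $\cO_v$. Then $K_v=G(\cO_v)$ is a $\sigma$-stable hyperspecial subgroup, and $\sigma$ preserves a pinning over $\cO_v$. The group $G_v$ is split if $\varepsilon$ is trivial at $v$. Otherwise it is unramified, and Frobenius acts on $X$ through $\sigma$. We put $(X_v,W_v)=(X,W)$ in the first case, and $(X_v,W_v)=(X^{\sigma},W^{\sigma})$ in the second. We also require $S$ to contain the finitely many places excluded in Section 5.

\section{Hecke eigensystems mod $p$}

\subsection{Algebraic modular forms mod $p$}

The following lemma is well known. It applies equally to $H'$.

\begin{lem}\label{weights}
The Hecke eigenvalues outside $S$ of an automorphic representation of $H$, unramified outside $S$, lie in $\bar{\Z}_p$. Their reductions are exactly the eigensystems of nonzero locally constant eigenfunctions
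$$
\psi:H(F)\backslash H(\A_F^f)\rightarrow\bar{\F}_p,
$$
spherical outside $S$. In particular, $\Fr$ permutes the automorphic eigensystems.
\end{lem}

\begin{proof}
Let $\pi$ have vectors fixed by a compact open subgroup $U$, hyperspecial outside $S$. By [Gro], $\eta_{\pi}$ is the eigensystem of a function $\phi$ on $H(F)\backslash H(\A_F^f)$ with values in an algebraic representation $V$ over a finite extension of $\Q_p$, such that $\phi(xu)=u_p^{-1}\phi(x)$ for $u\in U$. The functions with values in a $U_p$-stable lattice form a Hecke-stable lattice, so $\eta_{\pi}$ is integral. Scale $\phi$ to be primitive, reduce it, and take a nonzero coordinate. This gives $\psi$. Conversely, $\psi$ is a function on a finite double coset space, and its eigensystem lifts by Lemme 6.11 of [DS]. For the last claim, compose $\psi$ with $x\mapsto x^{p}$ or with its inverse.
\end{proof}

\subsection{The Brauer homomorphism}

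Let $v\notin S$, with uniformizer $\varpi$ and residue field of order $q$. Let $R$ be the unipotent radical of the Borel subgroup of the pinning. The Iwasawa decomposition reads
$$
G_v/K_v={\coprod}_{\lambda\in X_v}C_{\lambda},\qquad C_{\lambda}=R(F_v)\lambda(\varpi)K_v/K_v.
$$
The half sum $\rho$ of the positive roots is integral on $X$, and $q$ is a unit in $\Z_{(p)}$. So the Satake isomorphism is defined over $\Z_{(p)}$:
$$
\cH(G_v)\overset{\sim}{\longrightarrow}\Z_{(p)}[X_v]^{W_v},\qquad
h\mapsto{\sum}_{\lambda}q^{-\langle\rho,\lambda\rangle}\Big({\sum}_{x\in C_{\lambda}}h(x)\Big)e^{\lambda}.
$$
We use it as an identification, and similarly for $H_v$ and $H_v'$. The map $b$ from the introduction is then induced by $X_v\rightarrow X_{\sigma}$, and $i$ induces an injection of the mod $p$ Hecke algebra of $H_v$ into that of $H_v'$. For $h\in\cH(G_v)^{\sigma}$, let $\Br(h)$ be the restriction of $h$ to $H_v$, reduced mod $p$. This is the unnormalized Brauer homomorphism of [TV]. In our situation it is easily computed.

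\begin{lem}\label{brauer}
We have $(G_v/K_v)^{\sigma}=H_v/H(\cO_v)$. The map
$$
\Br:\cH(G_v)^{\sigma}\rightarrow\cH(H_v)\otimes\F_p
$$
is a surjective ring homomorphism, and $b\equiv i\circ\Br$ (mod $p$) on $\cH(G_v)^{\sigma}$.
\end{lem}

\begin{proof}
The cell $C_{\lambda}$ can only contain fixed points if $\lambda\in X^{\sigma}$. It is then the quotient of $R(F_v)$ by a $\sigma$-stable profinite group of order prime to $p$. Such a group has trivial $H^1(\langle\sigma\rangle,\cdot)$. Hence $C_{\lambda}^{\sigma}$ is the orbit of $\lambda(\varpi)$ under $R^{\sigma}(F_v)$, which is the corresponding cell for $H_v$. This proves the first claim.

Let $h=\sum a_{\lambda}e^{\lambda}$ be $\sigma$-invariant, and let $\lambda\in X^{\sigma}$. The sums of $h$ over $C_{\lambda}$ and over $C_{\lambda}^{\sigma}$ agree mod $p$. Also $\langle\rho,\alpha_I^{\vee}\rangle=|I|$ and $\langle\rho_H,\alpha_I^{\vee}\rangle=1$ are congruent mod $p-1$. So the normalizing powers of $q$ for $G_v$ and $H_v$ agree mod $p$, and we get
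$$
\Br(h)\equiv{\sum}_{\lambda\in X^{\sigma}}a_{\lambda}e^{\lambda}\pmod p.
$$
The remaining $\lambda$ fall into orbits of size $p$. On each orbit, both $a_{\lambda}$ and the image of $\lambda$ in $X_{\sigma}$ are constant. Hence $b(h)\equiv i(\Br(h))$. Since $i$ is injective, $\Br$ is a ring homomorphism.

Finally, an element of $X^{\sigma}$ is dominant for $H_0$ exactly when it is dominant for $G_0$. Thus $W_v\lambda\cap X^{\sigma}=W^{\sigma}\lambda$ for $\lambda\in X^{\sigma}$. So $\Br$ takes the sum over the orbit $W_v\lambda$, which is $\sigma$-invariant, to the sum over $W^{\sigma}\lambda$. This gives surjectivity.
\end{proof}

\section{Congruences}

This section contains the proof of Theorem A. By Lemma \ref{weights}, the reduction $\bar{\eta}_{\pi}$ is the eigensystem of a function $\psi$ with values in a finite field $k$. Let $\cO\subset\bar{\Z}_p$ be the ring of Witt vectors of $k$, and put
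$$
\m=\ker\{\bar{\eta}_{\pi}\circ\Br:\T\otimes\cO\rightarrow k\}.
$$
Let $K^S=\prod_{v\notin S}K_v$, and let $K_H^S$ be its intersection with $H(\A_F^f)$. Since the groups are definite, the spaces
$$
Z=G(F)\backslash G(\A_F^f)/K^S,\qquad Z_H=H(F)\backslash H(\A_F^f)/K_H^S
$$
are profinite. For a compact open subgroup $U\subset G_S$, let $M(U)$ be the module of $\cO$-valued functions on the finite set $Z/U$. The localization $M(U)_{\m}$ is a direct summand of it. Every operator which commutes with $\T$ preserves this summand and its canonical complement. We will use the following fact twice.

\begin{lem}\label{perm}
Let $P$ be a finite $p$-group. A direct summand of a finitely generated permutation $\cO[P]$-module is a permutation module.
\end{lem}

\begin{proof}
Every nonzero $k[P]$-module has nonzero invariants, and those of $k[P/Q]$ form a line. So $\cO[P/Q]$ is indecomposable for every subgroup $Q$. Now apply the Krull--Schmidt theorem.
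\end{proof}

\subsection{The trace of $\sigma$}

\begin{lem}\label{smith}
For every sufficiently small $\sigma$-stable $U$, the trace of $\sigma$ on $M(U)_{\m}$ is a positive integer.
\end{lem}

\begin{proof}
First, $Z_H\rightarrow Z$ is injective. Indeed, suppose $y'=\gamma yu$ with $y,y'\in H(\A_F^f)$, $\gamma\in G(F)$ and $u\in K^S$. Looking at a place in $S$ shows that $\gamma\in H(F)$, and then $u\in K_H^S$. Hence the level sets of $\psi$ are disjoint compact subsets of $Z$. They remain disjoint in $Z/U$ when $U$ is small. Extending by zero, we see that $\psi$ lies in the image of the restriction map
$$
\mathrm{res}:(M(U)\otimes k)^{\sigma}\rightarrow\{\text{functions $Z_H\rightarrow k$}\}.
$$
Let $\phi$ be $\sigma$-invariant, and let $h\in\cH(G_v)^{\sigma}$. For $y\in H(\A_F^f)$, the summand in
$$
(h\phi)(y)={\sum}_{x\in G_v/K_v}h(x)\phi(yx)
$$
is a $\sigma$-invariant function of $x$. In characteristic $p$ only the fixed points contribute. So $\mathrm{res}(h\phi)=\Br(h)\,\mathrm{res}(\phi)$, by Lemma \ref{brauer}. As $\m$ kills $\psi$, it follows that $\psi=\mathrm{res}(\phi)$ for some $\phi\in(M(U)_{\m}\otimes k)^{\sigma}$.

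By Lemma \ref{perm}, $M(U)_{\m}\simeq\cO^d\oplus\cO[\langle\sigma\rangle]^e$, and the trace of $\sigma$ is $d$. Suppose $d=0$. Then $\phi=(1+\sigma+\cdots+\sigma^{p-1})\phi'$ for some $k$-valued $\phi'$. Such a function vanishes at the fixed points of $\sigma$, which contradicts $\psi\neq0$.
\end{proof}

\subsection{The twisted character near $\sigma$}

Write $G_p=\prod_{w|p}G_w$, and similarly $H_p$. At each $v\in S$ not dividing $p$ we fix a $\sigma$-stable compact open subgroup $U_v$, and we call their product $U^p$. We take it so small that Lemma \ref{smith} applies to $U^pK$ for all small $\sigma$-stable $K\subset G_p$. The space $\cA^{U^p}$ is an admissible representation of $G_p\rtimes\langle\sigma\rangle$. For $f\in C_c^{\infty}(G_p\sigma)$, let $\Theta(f)$ be the trace of $f$ on it. Let $\Theta_{\m}(f)$ be the trace on the sum of the $\eta$-eigenspaces with $\eta\equiv\eta_{\pi}\circ\Br$. Both distributions are invariant under conjugation by $G_p$. We compare them with
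$$
O_{\sigma}(f)=\int_{H_p\backslash G_p}f(g^{-1}\sigma g)\,dg.
$$
Since $H$ is simply connected, $H^1(F_w,H)$ is trivial by Kneser's theorem. Consequently:
\begin{equation}\label{kneser}
\text{an element of $G_p\sigma$ geometrically conjugate to $\sigma$ is $G_p$-conjugate to $\sigma$.}
\end{equation}

\begin{prop}\label{key}
There are an invariant open neighborhood $\Omega$ of $\sigma$ in $G_p\sigma$, and a real number $m>0$, such that $\Theta_{\m}(f)=m\,O_{\sigma}(f)$ for all $f$ supported in $\Omega$.
\end{prop}

\begin{proof}
Let $K\subset G_p$ be a small torsion-free open pro-$p$ subgroup, stable under $\sigma$. An element $x\in K\sigma$ of finite order satisfies $x^p=1$. Such elements fall into finitely many geometric conjugacy classes, all of them closed. So, by (\ref{kneser}), we may shrink $K$ until every element of finite order in $K\sigma$ is $G_p$-conjugate to $\sigma$. Let $\Omega$ be the union of the $G_p$-conjugates of $K\sigma$.

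Let $K'$ be a $\sigma$-stable open normal subgroup of $K$. Then $M(U^pK')$ is a permutation module for the finite $p$-group $(K/K')\rtimes\langle\sigma\rangle$. By Lemma \ref{perm}, so are its localization at $\m$ and the complementary summand. Permutation characters are non-negative. Hence, for $x\in K\sigma$,
$$
0\leq\Theta_{\m}(1_{K'x})\leq\Theta(1_{K'x})=\vol(K')\cdot\#\{\text{fixed points of $x$ on $Z/U^pK'$}\}.
$$
Thus $\Theta_{\m}$ is a non-negative measure on $K\sigma$, and by invariance on $\Omega$.

Suppose $x\in K\sigma$ lies in its support. Then $x$ has a fixed point on every $Z/U^pK'$, and by compactness it has one on $Z/U^p$. This means that $x$ is the $p$-component of an element of $K^SU^pK\sigma$ which is conjugate under $G(\A_F^f)$ to some $\gamma\sigma$, with $\gamma\in G(F)$. Now $G(F)$ is discrete in $G(\A_F^f)$, because $G$ is definite, and $\gamma\sigma$ lies in a compact group. So $\gamma\sigma$ has finite order, and so does $x$. By the choice of $K$, it is conjugate to $\sigma$.

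We have shown that $\Theta_{\m}|_{\Omega}$ is an invariant measure on the closed orbit $H_p\backslash G_p$. It therefore equals $m\,O_{\sigma}$ for some $m\geq0$. Finally $\Theta_{\m}(1_{K\sigma})>0$ by Lemma \ref{smith}, so $m>0$.
\end{proof}

\subsection{The Euler--Poincar\'e functions of Kottwitz}

Let $w|p$. The centralizer $G_{\delta}$ of a semisimple $\delta\in G_w\sigma$ is a connected reductive group, since $G$ is simply connected [St1]. We give its group of $F_w$-points a Haar measure, and write $O_{\delta}$ for the orbital integral. For stably conjugate strongly regular elements the centralizers are canonically isomorphic, and we use corresponding measures.

\begin{thm}\label{ep}
There is a function $f_w^{\mathrm{EP}}\in C_c^{\infty}(G_w\sigma)$ with $O_{\sigma}(f_w^{\mathrm{EP}})\neq0$, such that for strongly regular $\delta$,
$$
O_{\delta}(f_w^{\mathrm{EP}})=\begin{cases}\vol(G_{\delta}(F_w))^{-1}&\text{if $\delta$ is elliptic,}\\ 0&\text{otherwise.}\end{cases}
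$$
\end{thm}

\begin{proof}
This is the twisted form of Theorem 2 in [Ko2]; compare Section 8 of [BLS]. We recall the argument. The group $G_w\rtimes\langle\sigma\rangle$ acts on the building of $G_w$. For a facet $\mathcal{F}$, let $P_{\mathcal{F}}$ be its stabilizer in $G_w$. For $x\in G_w\sigma$, let $\mathrm{sgn}_{\mathcal{F}}(x)$ be the sign of $x$ on the vertices of $\mathcal{F}$ if $x$ preserves $\mathcal{F}$, and zero if not. Put
$$
f_w^{\mathrm{EP}}={\sum}_{\mathcal{F}}(-1)^{\dim\mathcal{F}}\vol(P_{\mathcal{F}})^{-1}\mathrm{sgn}_{\mathcal{F}},
$$
where $\mathcal{F}$ runs over the facets modulo $G_w$. For semisimple $\delta$, unfolding gives the finite sum
$$
O_{\delta}(f_w^{\mathrm{EP}})={\sum}_{\mathcal{F}}(-1)^{\dim\mathcal{F}^{\delta}}\vol(P_{\mathcal{F}}\cap G_{\delta}(F_w))^{-1},
$$
now taken over the $\delta$-stable facets modulo $G_{\delta}(F_w)$. If $\delta$ has no fixed point in the building, this is zero. Otherwise the fixed set is contractible, and the sum is the ratio of the Euler--Poincar\'e measure of $G_{\delta}(F_w)$ to the chosen one. By Section 3 of [Ser], the Euler--Poincar\'e measure is nonzero for a semisimple group, has mass one for an anisotropic torus, and vanishes for other tori. It remains to note that $\sigma$, and any elliptic $\delta$, lies in a compact group and so has a fixed point.
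\end{proof}

\noindent In particular $f_w^{\mathrm{EP}}$ is stabilizing. We now cut down its support. Let $\chi$ be the map from $G\sigma$ to its affine quotient by conjugation. It is constant on stable classes, and we use the same letter for the induced map on $G_p\sigma$.

Suppose $x\in G_p\sigma$ and $\chi(x)=\chi(\sigma)$. The semisimple part of $x$ is then geometrically conjugate to $\sigma$. By (\ref{kneser}), $x$ is $G_p$-conjugate to $u\sigma$ with $u\in H_p$ unipotent. The $H_p$-conjugates of $u$ come arbitrarily close to $1$, so $x\in\Omega$. It follows that the compact set
$$
\chi\big(\mathrm{supp}(\otimes_{w|p}f_w^{\mathrm{EP}})\smallsetminus\Omega\big)
$$
does not contain $\chi(\sigma)$. Choose a compact open neighborhood $\prod_{w|p}V_w$ of $\chi(\sigma)$ which is disjoint from it, and put
$$
f_w=f_w^{\mathrm{EP}}\cdot(1_{V_w}\circ\chi),\qquad f_p=\otimes_{w|p}f_w.
$$
Each $f_w$ is still stabilizing. The function $f_p$ is supported in $\Omega$, and $O_{\sigma}(f_p)\neq0$. At the other places of $S$ take $f_v=\vol(U_v)^{-1}1_{U_v\sigma}$. By Proposition \ref{key},
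$$
\sum_{\eta\equiv\eta_{\pi}\circ\Br}\Theta_{\eta}(f_S)=\Theta_{\m}(f_p)=m\,O_{\sigma}(f_p)\neq0.
$$
Some term of this finite sum is nonzero. This proves Theorem A.

\section{Descent from $G$ to $H'$}

We use the theory of twisted endoscopy for the pair $(G,\sigma)$, as developed in [KS] and [MW], and ordinary endoscopy for $H'$. Test functions are smooth and compactly supported. At the infinite places they are also finite under a maximal compact subgroup.

\subsection{The principal endoscopic datum}

An endoscopic datum $E$ for $(G,\sigma)$ involves a semisimple element $s\sigma\in\hat{G}\sigma$, whose connected centralizer is $\hat{E}$. We call it \emph{principal} if $s\sigma$ is conjugate to $\sigma$. Since $\hat{G}$ has trivial center, the subgroup of ${}^LG$ attached to a datum with $s=1$ must commute with $\sigma$. It is therefore
$$
\hat{G}^{\sigma}\times W_F={}^LH_0'\subset{}^LG.
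$$
So there is just one principal datum up to equivalence, locally and globally. It is elliptic, its group is $H_0'$, and the associated map of spherical Hecke algebras is $b$. The cocycle $a$ of Section 2 lifts to a cochain in $H_0$, which is fixed by $\sigma$. For this reason the norm correspondence takes values in the group $H_0'$ itself, and no central twist intervenes.

Likewise, an endoscopic datum for $H'$ is principal if $s=1$. Again it is unique, and its group is $H_0'$. In both settings, a global datum which is not principal is not principal at any place.

\subsection{Matching functions}

A function $f^E$ is a \emph{transfer} of $f$ if, for all strongly $G$-regular $\gamma$,
$$
SO_{\gamma}(f^E)={\sum}_{\delta}\Delta(\gamma,\delta)O_{\delta}(f).
$$
Here $SO_{\gamma}$ is the stable orbital integral, and $\Delta$ is the transfer factor. The sum is over the conjugacy classes of $\delta$ with norm $\gamma$. These make up at most one stable class, and their centralizers are isogenous to that of $\gamma$.

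\begin{thm}\label{transfer}
At every place, every test function has a transfer to every endoscopic datum. For almost all $v$, and all $h\in\cH(G_v)$, the function $b(h)$ is a transfer of $g\sigma\mapsto h(g)$ to $H_0'$.
\end{thm}

\begin{proof}
At finite places the existence of transfer, and the case where $h$ is the unit, follow from [Wal] and [Ngo]. The case of general $h$ is the main result of [LMW]. At real places transfer is proved in [She], and the finiteness condition is dealt with in Chapter IV of [MW].
\end{proof}

\begin{lem}\label{vanish}
Let $w|p$, and let $f_w$ be stabilizing. Then $0$ is a transfer of $f_w$ to every non-principal datum.
\end{lem}

\begin{proof}
We need only consider a $\gamma$ which is the norm of an elliptic $\delta$. Let $D=G_{\delta}$. This is an anisotropic torus, and its dual is $\hat{D}=\hat{T}/(1-\sigma)\hat{T}$. As $H^1(F_w,G)$ is trivial, the conjugacy classes in the stable class of $\delta$ are parametrized by the whole of $H^1(F_w,D)$. By Theorem 5.1.D of [KS], $\Delta(\gamma,\cdot)$ varies on them by a character $\kappa$. Up to inversion, $\kappa$ is given by the image of $s$ in $\hat{D}$, where $s\sigma$ has been conjugated into $\hat{T}\sigma$.

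The Galois invariants of $\hat{D}$ are finite, so they form exactly the dual of $H^1(F_w,D)$ by Tate--Nakayama duality. If $\kappa$ were trivial, we would have $s\in(1-\sigma)\hat{T}$, and the datum would be principal. So $\kappa\neq1$. Since the orbital integrals of $f_w$ are constant on the stable class, the sum defining the transfer vanishes.
\end{proof}

\noindent We also need to go from $H_0'$ to its inner form $H'$.

\begin{thm}\label{cusp}
Let $v$ be a place above $p$ or infinity. Let $f_v^*$ be a test function on $H_0'(F_v)$ whose stable orbital integrals vanish at the non-elliptic strongly regular elements. Then $f_v^*$ is a transfer of a test function $f_v'$ on $H_v'$. If $v$ is finite, $f_v'$ can be chosen to have transfer $0$ to every non-principal datum for $H'$.
\end{thm}

\begin{proof}
Let $v$ be finite. Transfer identifies the space of cuspidal orbital integrals on $H_v'$ with the direct sum, over the elliptic data, of the spaces of cuspidal stable orbital integrals invariant under the automorphisms of the datum. This is Proposition 3.5 of [Ar1]; see also I.4.11 in [MW]. Take the element with principal component $f_v^*$ and all other components zero. Being cuspidal, it also transfers to zero on the non-elliptic data.

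Let $v$ be real. Then $f_v^*$ has the same stable orbital integrals as a finite combination of the Euler--Poincar\'e functions of [CD]; see Chapter IV of [MW]. Each of these is a transfer of a multiple of an irreducible character of the compact group $H_v'$.
\end{proof}

\subsection{The stable trace formula}

Write $[G]=G(F)\backslash G(\A_F)$, and similarly $[H']$. Both quotients are compact.

\begin{thm}\label{stable}
For factorizable test functions $f$ on $G(\A_F)\sigma$ and $f'$ on $H'(\A_F)$,
$$
\tr(f|L^2[G])={\sum}_E\iota(E)S^E(f^E),\qquad
\tr(f'|L^2[H'])={\sum}_{E'}\iota'(E')S^{E'}(f'^{E'}).
$$
The sums are over the elliptic endoscopic data for $(G,\sigma)$ and for $H'$, and the coefficients are nonzero constants. The distributions $S^E$ and $S^{E'}$ are stable. The two principal data give the same distribution $S^{H_0'}$.
\end{thm}

\begin{proof}
The first formula is the main theorem of [MW], and the second is that of [Ar2], in the special case of anisotropic groups.
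\end{proof}

\noindent {\it Remark}. The general results of [MW] and [Ar2] are deduced from the weighted fundamental lemma, which serves to treat the non-elliptic terms. Our two trace formulas have no such terms. The stabilization of the elliptic part is older, and is due to Kottwitz [Ko1], and in the twisted case to Kottwitz--Shelstad [KS] and Labesse [La2]. Either version will do, since we use nothing about $S^E$ beyond what is stated.

\subsection{An identity of traces}

We now prove Theorem B. At the infinite places let $f_v$ be the constant function of integral one on $G_v\sigma$. For $v\in S$ or $v|\infty$, let $f_v^*$ be a transfer of $f_v$ to $H_0'$. We define functions $f_v'$ on $H_v'$ as follows.
\begin{itemize}
\item If $v\in S$ does not divide $p$, then $H_v'$ is split, and we take $f_v'=f_v^*$.
\item If $v|p$, the stable orbital integrals of $f_v^*$ vanish off the elliptic set, because $f_v$ is stabilizing. We take $f_v'$ from Theorem \ref{cusp}, with vanishing non-principal transfers.
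\item If $v|\infty$, they vanish off the elliptic set because $G_v$ is compact. Again we take $f_v'$ from Theorem \ref{cusp}.
\end{itemize}
Outside $S$, use an arbitrary $h\in\T$ on $G$, and $b(h)$ on $H'$. By Theorem \ref{transfer}, the two global functions have a common transfer to $H_0'$, up to a nonzero scalar which depends only on normalizations. In the first formula of Theorem \ref{stable}, all non-principal terms vanish by Lemma \ref{vanish}. In the second they vanish by the choice of $f_v'$ at $v|p$. Hence there is a constant $C\neq0$ such that, for all $h\in\T$,
$$
{\sum}_{\eta}\Theta_{\eta}(f_S)\,\eta(h)=C\,{\sum}_{\pi'}m(\pi')\tr(\pi'_{\infty}\otimes\pi'_S)(f'_{\infty}\otimes f'_S)\,\eta_{\pi'}(b(h)).
$$
Here $\pi'$ runs over the automorphic representations of $H'$ unramified outside $S$, and $m(\pi')$ is the multiplicity. On each side only finitely many coefficients are nonzero, and the coefficients do not depend on $h$. Distinct characters of $\T$ are linearly independent. So every $\eta$ with $\Theta_{\eta}(f_S)\neq0$ equals $\eta_{\pi'}\circ b$ for some $\pi'$. This proves Theorem B.

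\subsection{Reduction mod $p$}

Finally we prove Theorem C. Let $c$ come from $\pi$. Theorems A and B give an automorphic representation $\pi'$ of $H'$ with $\bar{\eta}_{\pi}\circ\Br=\bar{\eta}_{\pi'}\circ b$ on $\T$. By Lemma \ref{brauer}, the right-hand side is $\bar{\eta}_{\pi'}\circ i\circ\Br$, and $\Br$ is surjective. Therefore $\bar{\eta}_{\pi}=\bar{\eta}_{\pi'}\circ i$. If $c'$ is the mod $p$ eigensystem of $\pi'$, this says that $c=\tau'(c')$. Hence
$$
\tau(c)=\tau\tau'(c')=\Fr(c'),
$$
which is automorphic by Lemma \ref{weights}. If $H$ is split at the finite places not dividing $p$, the same result applies with $H$ and $H'$ interchanged. Both composites of the two transfers are $\Fr$, which is a bijection by Lemma \ref{weights}. Theorem C follows.

\medskip

\noindent For Corollary 1, recall that the nonzero weights of $r$ are the short roots of $\hat{H}$, and that its zero weight has multiplicity half the rank. Pulling back by $\tau$ takes the short roots to the long roots. So the weights of $r$ and of $r\circ\tau$ together are those of the adjoint representation. It remains to take for $\widetilde{\pi}$ an automorphic representation with eigensystem $\tau(c)$.

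\end{document}
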